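\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{One-ended spanning forests for arbitrary measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

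\begin{document}

\begin{abstract}
We prove that a locally finite Borel graph whose components are infinite and not two-ended has a one-ended spanning forest almost everywhere, with respect to any Borel probability measure. This settles a conjecture of Conley, Gaboriau, Marks, and Tucker-Drob. The proof takes an edge-deletion idea of Bowen, Gir\~ao, Jard\'on-S\'anchez, and Terlov beyond the hyperfinite setting.
\end{abstract}

\maketitle

\section{Introduction and main results}

Measurable combinatorics asks which constructions of graph theory can be carried out by measurable rules; see \cite{KM20} for a survey. The setting is a \textbf{Borel graph} $\cG$, that is, a graph on a standard Borel space $X$ with a Borel edge relation, together with a Borel probability measure $\nu$ on $X$. We say that $\cG$ has a property \textbf{a.e.} if its restriction to some conull Borel union of components has it. Much of the theory assumes that $\cG$ is probability measure preserving (pmp), or that it is \textbf{hyperfinite}, meaning an increasing union of Borel graphs with finite components. We will assume neither.

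Many algorithms on finite graphs work along a spanning tree, from the leaves to the root. In an infinite graph the root can be placed at infinity, provided that only finitely many vertices lie behind each vertex. This leads to the following notion.

\begin{definition}
The \textbf{number of ends} of a connected locally finite graph is the supremum, over finite sets $K$ of vertices, of the number of infinite components left when $K$ is deleted. A graph is \textbf{aperiodic} if all of its components are infinite. A \textbf{one-ended spanning forest} of a locally finite graph is an acyclic subgraph that contains every vertex and has only one-ended components.
\end{definition}

Such forests underlie the measurable Brooks theorem \cite{CMT}, the strong treeability of surface groups \cite{CGMT}, and the construction of perfect matchings in hyperfinite graphings \cite{BKS}. They need not exist in the purely Borel sense. In a $d$-regular graph they yield a Borel $d$-coloring \cite{CMT}, and Marks \cite{Marks} found acyclic $d$-regular Borel graphs with no such coloring.

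Once null sets are ignored, one obstruction remains visible. In the graph of an irrational rotation every component is a line. A one-ended spanning forest would omit exactly one edge of each line, and so would produce a Vitali set. More generally, a Borel graph with two-ended components can have a Borel one-ended spanning forest only if it is \textbf{smooth}, that is, only if some Borel set contains exactly one vertex of each component.

Conley, Gaboriau, Marks, and Tucker-Drob \cite[Theorem 2.1]{CGMT} showed that for pmp graphs there is no other obstruction, and they conjectured that the same is true for every measure. Precisely, the conjecture that follows their theorem states that \emph{a locally finite Borel graph that is $\nu$-nowhere smooth has a Borel one-ended spanning forest a.e.\ if and only if its two-ended components form a $\nu$-null set.} Their proof in the pmp case treats hyperfinite and non-hyperfinite graphs separately. The first part, found independently by Tim\'ar \cite{Timar}, starts from a spanning tree with at most two ends. The second converts the growth of balls into a bound on the measure of a net. Both parts depend on the invariance of $\nu$.

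For general measures, the conjecture was proved for acyclic graphs by Conley, Marks, and Tucker-Drob \cite[Theorem 1.5]{CMT}, for Borel planar graphs in \cite{CGMT}, and for Schreier graphs of free actions of one-ended amenable groups by Bowen, Poulin, and Zomback \cite{BPZ}. Most recently, Bowen, Gir\~ao, Jard\'on-S\'anchez, and Terlov \cite{BGJT} showed that every one-ended, locally finite, hyperfinite graph has a measurable one-ended spanning \emph{tree}, that is, a forest as above with the same components as the graph. Such a tree forces hyperfiniteness, so beyond their setting one has to look for forests. To our knowledge, the conjecture has remained open there.

Our main result proves the conjecture in full, and also accounts for the smooth part of the graph.

\begin{theorem}\label{thm:main}
Let $\cG$ be an aperiodic, locally finite Borel graph on a standard probability space $(X,\nu)$, and let $X_2$ be the union of its two-ended components. Then $\cG$ has a Borel one-ended spanning forest a.e.\ if and only if its restriction to $X_2$ is smooth a.e. In particular, such a forest exists whenever $\nu(X_2)=0$.
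\end{theorem}

The idea that we take from \cite{BGJT} is that edge-connectivity produces subgraphs of small measure, however the measure is distributed over the edges, and that subgraphs of vanishing measure produce one-ended trees. In that paper, the edges of a finite $3$-edge-connected graph are doubled, three spanning trees are packed into the result by the Nash-Williams--Tutte theorem \cite{NW,Tutte}, and the lightest tree is kept. It carries at most $2/3$ of the weight. Hyperfiniteness supplies the finite graphs to which this is applied.

We prove a form of this step that needs no finite pieces. It gives the factor $2/k$ for connectivity $k$, and it measures connectivity only between a chosen set of vertices and infinity. Below, $\partial S$ is the set of edges leaving $S$. Measure class preserving (mcp) graphs and edge measures are defined in Section~\ref{sec:measured}.

\begin{theorem}\label{thm:rounding}
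Let $\cG$ be an aperiodic, locally finite, mcp graph on $(X,\nu)$ with an edge measure $\mu$. Let $B\subseteq X$ be Borel, and let $c\colon E(\cG)\to[0,\infty)$ be a Borel function such that
\begin{equation}\label{eq:cover}
\sum_{e\in\partial S}c(e)\geq 1\qquad\text{for every finite $S\subseteq X$ that meets $B$.}
\end{equation}
Then there is an aperiodic Borel subgraph $\cH\subseteq\cG$ that contains a.e.\ point of $B$ and satisfies
\[
\mu(E(\cH))\leq 2\int c\,d\mu .
\]
\end{theorem}

The analogue for finite graphs is the classical bound of $2$ on the integrality gap of the cut relaxation of the Steiner tree problem \cite{GB,AKR,GW}, and our proof adapts the moat-packing argument from that literature. The construction and its analysis are arranged to be invariant under rescaling of the edge lengths. This allows the Radon--Nikodym cocycle to serve as the length, and mass transport to replace summation over the graph. We do not use the main theorems of \cite{CGMT} or \cite{BGJT}, so we also obtain a new proof in the pmp case.

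We record two consequences of Theorem~\ref{thm:main}. The first was proved in \cite{CGMT} for pmp actions, and for arbitrary measures when $d=2$.

\begin{cor}\label{cor:manifold}
Let $M$ be a closed, aspherical, triangulated manifold of dimension $d\geq2$, with universal cover $\widetilde M$. Let $\Gamma=\pi_1(M)$ act freely by Borel automorphisms on a standard Borel space $X$, and let $\nu$ be any Borel probability measure on $X$. Then, on a $\Gamma$-invariant conull Borel set, there is an equivariant Borel map $x\mapsto K_x$ into the contractible subcomplexes of the $(d-1)$-skeleton of $\widetilde M$.
\end{cor}

In the language of \cite{CGMT}, the orbit equivalence relation has geometric dimension at most $d-1$ a.e. The second consequence requires no unimodularity, stationarity, or amenability.

\begin{cor}\label{cor:perc}
Let $(G,o)$ be a random connected, locally finite, rooted graph that is a.s.\ infinite and not two-ended. Then $G$ has a one-ended spanning forest that is a factor of i.i.d. Consequently, in any $\Gamma$-invariant percolation on a connected locally finite graph, the infinite clusters that are not two-ended can be given one-ended spanning forests so that the joint law is $\Gamma$-invariant.
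\end{cor}

\subsection*{Organization}
Section~\ref{sec:defs} fixes notation and collects the standard facts that we need. Section~\ref{sec:proof} opens with an outline, and deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:rounding} and three propositions. These are proved in Sections~\ref{sec:light}--\ref{sec:ends}. The two corollaries are proved in Section~\ref{sec:applications}.

\section{Basic definitions}\label{sec:defs}

\subsection{Graph theory}

Let $G=(V,E)$ be a graph. For $S\subseteq V$ we write $G[S]$ for the induced subgraph and $\partial S$ for the set of edges with exactly one endpoint in $S$. We call $S$ \textbf{connected} if $G[S]$ is. The set of vertices at graph distance at most $r$ from a vertex $x$, or from a set $S$, is denoted by $N_r(x)$ or $N_r(S)$. Paths do not repeat vertices, and a \textbf{ray} is a one-way infinite path.

Deleting a finite set from a connected locally finite graph leaves finitely many components. The number of infinite ones does not decrease when the finite set is enlarged.

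If $G$ is connected, and $S$ and $V\setminus S$ are both nonempty and connected, then $\partial S$ is a \textbf{bond} with \textbf{sides} $S$ and $V\setminus S$. A bond determines its sides. The next lemma is due to Thomassen and Woess \cite[Proposition 4.1]{TW}.

\begin{lemma}\label{lem:bonds}
For every $k\in\N$, each edge of a connected graph lies in only finitely many bonds with at most $k$ edges.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being empty. If an edge $e$ lies on no cycle, then $\{e\}$ is the only bond containing it. Otherwise, fix a cycle through $e$. A bond containing $e$ contains a second edge of this cycle, and removing $e$ from it gives a bond of the connected graph $G-e$. Now apply the inductive hypothesis in $G-e$ to each of the remaining edges of the cycle.
\end{proof}

\subsection{Borel and measured combinatorics}\label{sec:measured}

Let $\cG$ be a locally finite Borel graph on $X$. The \textbf{saturation} $[A]$ of a set $A\subseteq X$ is the union of the components that meet $A$, and $A$ is \textbf{invariant} if $[A]=A$. We regard $E(\cG)$ as a standard Borel space of unordered pairs. We fix a Borel linear order on $X$ and use the Lusin--Novikov theorem without comment. In particular, $\cG$ is smooth as soon as some Borel set meets every component in a nonempty finite set. We also use two standard facts about a countable Borel equivalence relation.

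\begin{itemize}
\item If all classes are infinite, then there is a decreasing sequence of Borel sets with empty intersection, each meeting every class. This is the \textbf{marker lemma} \cite[Lemma 6.7]{KM04}.
\item Every Borel family of nonempty finite sets, each contained in a class, has a Borel subfamily that is maximal among its pairwise disjoint subfamilies \cite[Lemma 7.3]{KM04}.
\end{itemize}

A function $f\colon A\to A$ that sends each vertex to one of its neighbors is \textbf{one-ended} if there is no infinite sequence $x_0,x_1,\dots$ with $f(x_{i+1})=x_i$ for all $i$. By K\H{o}nig's lemma, this says that $f$ has no periodic points and each vertex has finitely many iterated preimages. The edges $\{x,f(x)\}$ then form a one-ended spanning forest of $\cG[A]$. Conversely, such a forest gives a one-ended function by pointing towards the end. We call a Borel set $A$ \textbf{forested} if it carries a Borel one-ended function. A countable union of invariant forested sets is forested.

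Case (i) of the following lemma is \cite[Lemma 3.2]{CMT}. We include the short proof given there.

\begin{lemma}\label{lem:forested}
Let $A\subseteq X$ be Borel. Then $[A]$ is forested in each of the following cases.
\begin{enumerate}
\item[(i)] There are Borel sets $A=A_0\supseteq A_1\supseteq\cdots$ with empty intersection such that $A_{n+1}$ meets every component of $\cG[A_n]$.
\item[(ii)] $A$ is forested.
\item[(iii)] $\cG[A]$ is aperiodic and smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may replace $A_0$ by $[A]$. For $x\in A_n\setminus A_{n+1}$, let $g_n(x)$ be the least neighbor of $x$ in $A_n$ that is closer to $A_{n+1}$ in $\cG[A_n]$. Let $Y_n$ be the set of $x\in A_n\setminus A_{n+1}$ with infinitely many iterated $g_n$-preimages. Each $x\in Y_n$ has a $g_n$-preimage in $Y_n$, and we let $f(x)$ be the least one. On the rest of $A_n\setminus A_{n+1}$, put $f=g_n$.

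Suppose that $f(x_{i+1})=x_i$ for all $i$. Since $f(A_n)\subseteq A_n$ for all $n$, the sequence eventually stays in a single set $A_n\setminus A_{n+1}$. It cannot stay in $Y_n$, because its distance to $A_{n+1}$ would decrease forever. Since $f(Y_n)\subseteq Y_n$, it eventually stays outside $Y_n$. From then on it is an infinite backward orbit of $g_n$, so its terms lie in $Y_n$, a contradiction.

(ii) If $f$ is a Borel one-ended function on $A$, apply (i) with $A_n=f^n(A)$.

(iii) Choose one vertex in each component of $\cG[A]$ in a Borel way. Delete from $\cG[A]$ all vertices at $\cG[A]$-distance less than $n$ from a chosen vertex, and let $A_n$ be the union of the infinite components that remain. Then (i) applies.
\end{proof}

By (ii), if a Borel subforest has one-ended trees covering a conull set, then $\cG$ has a Borel one-ended spanning forest a.e.\ in our sense. So our convention agrees with that of \cite{CGMT}.

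The graph $\cG$ is \textbf{mcp} on $(X,\nu)$ if the saturation of every null set is null. Every Borel probability measure can be replaced by one for which $\cG$ is mcp and which has the same invariant null sets; see \cite[Section 8]{KM04}. The graph is \textbf{nowhere smooth} if every invariant Borel set on which it is smooth is null.

Suppose that $\cG$ is mcp and aperiodic. For $F\subseteq E(\cG)$, let $V(F)$ be the set of endpoints of edges in $F$. An \textbf{edge measure} is a finite Borel measure $\mu$ on $E(\cG)$ such that $\mu(F)=0$ if and only if $\nu(V(F))=0$. One example is the probability measure
\[
\mu_\nu(F):=\int_X\frac{\deg_F(x)}{\deg_\cG(x)}\,d\nu(x).
\]
For all Borel $A\subseteq X$ and $F\subseteq E(\cG)$, and all $\Delta\in\N$, it satisfies
\begin{equation}\label{eq:compare}
\mu_\nu(E(\cG[A]))\leq\nu(A)
\qquad\text{and}\qquad
\nu(V(F))\leq\nu(\{x:\deg_\cG(x)>\Delta\})+\Delta\,\mu_\nu(F).
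\end{equation}

Write $e\sim e'$ if the edges $e$ and $e'$ lie in the same component. This equivalence relation preserves the null sets of any edge measure $\mu$, so it has a \textbf{Radon--Nikodym cocycle} \cite[Section 8]{KM04}. This is a Borel function $\w^e(e')>0$, defined for $e\sim e'$, which satisfies $\w^e(e')\w^{e'}(e'')=\w^e(e'')$ and the \textbf{Mass Transport Principle}: for every Borel $\varphi\geq0$,
\begin{equation}\label{eq:mtp}
\int\sum_{e\sim e'}\varphi(e',e)\,d\mu(e')=\int\sum_{e'\sim e}\varphi(e',e)\,\w^e(e')\,d\mu(e).
\end{equation}
Thus each $\w^e$ is a positive function on the edges of a component, with $\w^e(e)=1$, and changing $e$ multiplies this function by a constant.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

In this section $\cG$ is always an aperiodic, locally finite Borel graph on $X$. Whenever a measure $\nu$ is involved, we assume, as we may, that $\cG$ is mcp.

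We begin with an outline. In \cite{BGJT}, a one-ended tree is assembled from a nested sequence of subgraphs of vanishing measure, each of which retains the end of every component. For a forest, much less is needed. The subgraphs need not be nested, and they only have to be aperiodic. We prove the following in Section~\ref{sec:light}; for a related sufficient condition see \cite[Lemma 2.5]{CGMT}.

\begin{prop}\label{prop:light}
Suppose that for every $\eps>0$ there is a Borel set $L\subseteq X$ that meets a.e.\ component, such that $\cG[L]$ is aperiodic and $\nu(L)<\eps$. Then $\cG$ has a Borel one-ended spanning forest a.e.
\end{prop}

Theorem~\ref{thm:rounding}, which is proved in Section~\ref{sec:rounding}, reduces the search for such sets to a fractional problem.

\begin{definition}
A \textbf{cut cover} for a set $B$ of vertices is a nonnegative function $c$ on the edges that satisfies \eqref{eq:cover}.
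\end{definition}

\begin{example}
If at least $k$ edges leave every nonempty finite set, then $c\equiv1/k$ is a cut cover for $X$. Theorem~\ref{thm:rounding} then gives an aperiodic spanning subgraph a.e.\ with at most a $2/k$ fraction of the edge measure. For an irrational rotation we have $k=2$, and such a subgraph must contain a.e.\ edge. So the constant $2$ in Theorem~\ref{thm:rounding} is optimal.
\end{example}

In a graph with infinitely many ends, a large ball is joined to infinity by many edge-disjoint rays, so a small constant will do outside the ball. This can fail in a one-ended graph, which may be exhausted by finite sets with boundaries of bounded size. In that case, however, the small cuts around large sets use only a small measure of edges, and we can afford to give those edges the value $1$. Section~\ref{sec:covers} turns these two observations into the following statement.

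\begin{prop}\label{prop:covers}
Suppose that $\cG$ is nowhere smooth and that every component has one or infinitely many ends. Then for every $\eps>0$ there are a Borel set $B$ meeting a.e.\ component and a Borel cut cover $c$ for $B$ with $\int c\,d\mu_\nu<\eps$.
\end{prop}

The remaining numbers of ends are handled by two known facts, see \cite{Miller} and \cite[Lemma 2.4]{CGMT}. For completeness, we prove them in Section~\ref{sec:ends}.

\begin{prop}\label{prop:ends}
The graph $\cG$ is smooth in each of the following cases.
\begin{enumerate}
\item[(i)] Every component has finitely many ends, and at least three.
\item[(ii)] Every component has two ends, and $X$ is forested.
\end{enumerate}
\end{prop}

Granting these statements, we can prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity follows from Proposition~\ref{prop:ends}(ii).

For sufficiency, choose an invariant Borel set of largest possible measure on which $\cG$ is smooth. It is forested by Lemma~\ref{lem:forested}(iii). If its complement is null we are done. Otherwise we restrict to the complement and normalize $\nu$, so that $\cG$ is nowhere smooth. By the hypothesis on $X_2$ and Proposition~\ref{prop:ends}(i), after discarding an invariant null set every component has one or infinitely many ends.

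Fix $\eps>0$, and choose $\Delta\geq1$ such that the vertices of degree greater than $\Delta$ have measure less than $\eps/2$. Proposition~\ref{prop:covers} gives a Borel set $B$ meeting a.e.\ component and a Borel cut cover $c$ for $B$ with $\int c\,d\mu_\nu<\eps/(4\Delta)$. Theorem~\ref{thm:rounding} gives an aperiodic Borel subgraph $\cH$ that contains a.e.\ point of $B$ and has $\mu_\nu(E(\cH))<\eps/(2\Delta)$. The vertex set $L$ of $\cH$ meets a.e.\ component, $\cG[L]$ is aperiodic, and $\nu(L)<\eps$ by \eqref{eq:compare}. Proposition~\ref{prop:light} completes the proof.
\end{proof}

\subsection{From small aperiodic subgraphs to one-ended forests}\label{sec:light}

The following lemma places a ball of prescribed radius on every component of a subgraph at negligible cost. It will be used again in Section~\ref{sec:covers}. All balls are taken in $\cG$.

\begin{lemma}\label{lem:balls}
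Let $A\subseteq X$ be Borel, and suppose that every Borel union of components of $\cG[A]$ on which $\cG[A]$ is smooth is null. Let $\rho\colon A\to\N$ be Borel and let $\eps>0$. Then there is a Borel set $Z\subseteq A$ that meets the $\cG[A]$-component of a.e.\ point of $A$ and satisfies
\[
\nu\Big(\bigcup_{z\in Z}N_{\rho(z)}(z)\Big)<\eps .
\]
\end{lemma}

\begin{proof}
Let $Y$ be the set of points of $A$ at which $\rho$ attains its minimum over their $\cG[A]$-component. The graph $\cG[A]$ is smooth on the union of the components that meet $Y$ in a finite set. This union is therefore null, and we remove it from $A$ and from $Y$. By the marker lemma, there are Borel sets $Y\supseteq Y_0\supseteq Y_1\supseteq\cdots$ with empty intersection, each meeting every remaining component of $\cG[A]$.

For fixed $r\geq0$, the sets $N_r(Y_j)$ decrease to the empty set as $j\to\infty$, by local finiteness. Choose $j(r)$ with $\nu(N_r(Y_{j(r)}))<2^{-r-1}\eps$, and put
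\[
Z:=\bigcup_{r\geq0}\{z\in Y_{j(r)}:\rho(z)=r\}.
\]
The measure bound follows by summing over $r$. Since $\rho$ is constant on the part of $Y$ in any one component of $\cG[A]$, the set $Z$ meets every remaining component.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:light}]
Choose an invariant forested set of largest possible measure, and suppose that it is not conull. Restricting to its complement and normalizing $\nu$, we may assume that every invariant forested set is null. By Lemma~\ref{lem:forested}(iii), Lemma~\ref{lem:balls} then applies to every Borel $A$ for which $\cG[A]$ is aperiodic.

For $n\geq0$, take $L_n$ as in the hypothesis with $\nu(L_n)<2^{-n}$. After discarding an invariant null set, each $L_n$ meets every component. For $x\in L_n$, let $\rho_n(x)$ be the distance in $\cG$ from $x$ to $L_{n+1}$. Lemma~\ref{lem:balls} gives a Borel set $Z_n\subseteq L_n$ such that
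\[
Q_n:=\bigcup_{z\in Z_n}N_{\rho_n(z)}(z)
\]
has measure less than $2^{-n}$. After discarding another invariant null set, $Z_n$ meets every component of $\cG[L_n]$ for every $n$. By the Borel--Cantelli lemma, we may also assume that no vertex lies in infinitely many of the sets $L_n\cup Q_n$.

Each ball in the definition of $Q_n$ is connected and meets $L_{n+1}$. Hence every vertex of $L_n\cup Q_n$ is joined to $L_{n+1}$ by a path inside $L_n\cup Q_n$. It follows that the sets
\[
A_n:=\bigcup_{j\geq n}(L_j\cup Q_j)
\]
are as in Lemma~\ref{lem:forested}(i). So the conull invariant set $[A_0]$ is forested, a contradiction.
\end{proof}

\subsection{Cut covers of small integral}\label{sec:covers}

\begin{proof}[Proof of Proposition~\ref{prop:covers}]
Fix an integer $k>3/\eps$. Let $D_n$ be the Borel set of edges that belong to a bond of their component having at most $k$ edges and a finite side with at least $n$ vertices. By Lemma~\ref{lem:bonds}, the sets $D_n$ decrease to the empty set. Fix $n$ with $\mu_\nu(D_n)<\eps/3$.

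Define a Borel function $\rho\colon X\to\N$ as follows. If $x$ lies in a one-ended component, let $\rho(x)$ be the least $r$ with $|N_r(x)|\geq n$. If $x$ lies in a component with infinitely many ends, let $\rho(x)$ be the least $r$ such that deleting $N_r(x)$ from that component leaves at least $k$ infinite components. Lemma~\ref{lem:balls}, applied with $A=X$, gives a Borel set $B$ meeting a.e.\ component such that $Q:=\bigcup_{z\in B}N_{\rho(z)}(z)$ has measure less than $\eps/3$. Put
\[
c:=\frac1k+\one_{D_n}+\one_{E(\cG[Q])}.
\]
By \eqref{eq:compare}, $\int c\,d\mu_\nu<\eps$.

To verify \eqref{eq:cover}, let $S$ be a finite set containing a point $z\in B$. Write $G$ for the component of $z$, and put $N:=N_{\rho(z)}(z)$. If $N\not\subseteq S$, then, as $N$ is connected, $\partial S$ contains an edge of $\cG[N]$. This edge has $c\geq1$, and we are done. So suppose that $N\subseteq S$. Let $S'$ be the component of $z$ in $\cG[S]$. Then $N\subseteq S'$ and $\partial S'\subseteq\partial S$.

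If $G$ has infinitely many ends, then $G-S'$ has at least $k$ components, and each is joined to $S'$ by an edge. So $|\partial S|\geq k$, which gives \eqref{eq:cover}.

If $G$ has one end, let $S''$ be the union of $S'$ and the finite components of $G-S'$. Then $S''$ is finite and connected, $|S''|\geq n$, and the complement of $S''$ in $G$ is the unique infinite component of $G-S'$. Hence $\partial S''$ is a bond, and it is contained in $\partial S$. Either it has more than $k$ edges, or it is a nonempty subset of $D_n$. In both cases \eqref{eq:cover} holds.
\end{proof}

\subsection{Rounding a cut cover}\label{sec:rounding}

We first work in a single infinite, connected, locally finite graph $G=(V,E)$, with a linear order on $V$ and a length function $\ell\colon E\to(0,\infty)$. The length $\ell(P)$ of a path or ray $P$ is the sum of the lengths of its edges. Let $d_\ell(x,y)$ be the infimum of the lengths of paths from $x$ to $y$. By local finiteness, this is a metric. Let $\delta(x)\in(0,\infty]$ be the infimum of the lengths of rays starting at $x$. If some ray has finite length, then $\delta$ is finite everywhere. We need two consequences of compactness.

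\begin{enumerate}
\item[(K1)] If $t<\delta(x)$, then only finitely many paths starting at $x$ have length at most $t$, since otherwise K\H{o}nig's lemma would give a ray of length at most $t$. Consequently, $d_\ell$-balls around $x$ of radius less than $\delta(x)$ are finite. Moreover, if $d_\ell(x,y)<\delta(x)$, then the shortest paths from $x$ to $y$ form a nonempty finite set.
\item[(K2)] The rays starting at $x$ form a compact space on which $\ell$ is lower semicontinuous. So if $\delta(x)<\infty$, the rays from $x$ of length $\delta(x)$ form a nonempty compact set, which has a lexicographically first element.
\end{enumerate}

The next lemma constructs the subgraph, together with a scheme for charging its length to the edges of $G$.

\begin{lemma}\label{lem:moats}
Let $B\subseteq V$ be nonempty, and suppose that $B$ is infinite or that $G$ has a ray of finite length. Then there are a countable family $(P_p)_{p\in\cM}$ of paths and rays of finite positive length, each starting in $B$, and numbers $m(p,e)\geq0$ for $p\in\cM$ and $e\in E$, with the following properties.
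\begin{enumerate}
\item[(a)] Every point of $B$ lies in an infinite component of $H:=\bigcup_{p\in\cM}P_p$.
\item[(b)] For every cut cover $c$ for $B$ and every $p\in\cM$, we have $\sum_{e\in E}c(e)\,m(p,e)\geq\ell(P_p)/2$.
\item[(c)] For every $e\in E$, we have $\sum_{p\in\cM}m(p,e)\leq\ell(e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add a new point $\infty$ to $B$. A \textbf{link} is either a pair $p=\{a,b\}$ of distinct points of $B$, with length $\ell(p):=d_\ell(a,b)$, or a pair $p=\{a,\infty\}$ with $a\in B$ and $\delta(a)<\infty$, with length $\ell(p):=\delta(a)$. Order the links by length. Among links of equal length, put those containing $\infty$ first, and break the remaining ties lexicographically. A link \textbf{leaves} a set $T\subseteq B$ if exactly one of its ends lies in $T$.

\begin{claim}\label{cl:least}
For every nonempty finite $T\subseteq B$ there is a least link $p_T$ leaving $T$. If $p_T=\{a,b\}$ with $a\in T$ and $b\in B$, then $d_\ell(a,b)<\delta(a)$.
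\end{claim}

\begin{proof}[Proof of claim]
Let $s:=\min_{a\in T}\delta(a)$. Suppose first that some link leaving $T$ has length $t<s$. By (K1), only finitely many links leaving $T$ have length at most $t$. So there is a least one, and its length is less than $s$.

Now suppose that there is no such link. Then $s<\infty$, because otherwise $B$ is infinite and some link of finite length leaves $T$. The least link leaving $T$ is then the first of the finitely many links $\{a,\infty\}$ with $a\in T$ and $\delta(a)=s$.
\end{proof}

Let $\cM$ be the set of all links of the form $p_T$. This is a wired minimal spanning forest on $B\cup\{\infty\}$; compare \cite{LPS}, and \cite{CTT} for spanning forests defined from a Radon--Nikodym cocycle. If $p=\{a,b\}\in\cM$ with $a<b$ in $B$, let $P_p$ be the lexicographically first shortest path from $a$ to $b$. It exists by Claim~\ref{cl:least} and (K1). If $p=\{a,\infty\}\in\cM$, let $P_p$ be the lexicographically first ray from $a$ of length $\delta(a)$. In both cases $\ell(P_p)=\ell(p)$.

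To prove (a), suppose that a point of $B$ lies in a finite component $K$ of the graph $(V,E(H))$. Let $T:=K\cap B$. Then $P_{p_T}$ meets $K$, and it is either a ray or contains a point of $B\setminus K$. This is a contradiction.

Next we assign to each link of $\cM$ its own point of $B$. When two clusters merge, the link is assigned to the one whose least element is larger, as in the elder rule of persistent homology \cite{EH}. For a link $p$, let $\Lambda_p$ be the graph on $B\cup\{\infty\}$ formed by all links smaller than $p$. Call a component of $\Lambda_p$ \textbf{bounded} if it is a finite subset of $B$.

\begin{claim}\label{cl:owner}
There is an injection $\alpha\colon\cM\to B$ such that, for every $p\in\cM$, the point $\alpha(p)$ is the least element of a bounded component of $\Lambda_p$.
\end{claim}

\begin{proof}[Proof of claim]
Let $p=p_T$. No link of $\Lambda_p$ leaves $T$. So the two ends of $p$ lie in different components of $\Lambda_p$, and at least one of these is bounded. If exactly one is bounded, let $\alpha(p)$ be its least element. If both are, let $\alpha(p)$ be the larger of their least elements.

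Suppose that $p<q$ in $\cM$. The component of $\alpha(p)$ in $\Lambda_q$ contains both of the components just considered. So it is unbounded, or it contains an element smaller than $\alpha(p)$. In either case $\alpha(q)\neq\alpha(p)$.
\end{proof}

For $p\in\cM$ and $0\leq t<\ell(p)/2$, let $C_t(p)$ be the component of $\alpha(p)$ in the graph formed by the links of length at most $2t$. All of these links are smaller than $p$. Hence $C_t(p)$ is a finite subset of $B$ with least element $\alpha(p)$. Since $\infty\notin C_t(p)$, we have $\delta(a)>2t$ for all $a\in C_t(p)$. By (K1), the set
\[
S_t(p):=\{x\in V: d_\ell(x,a)\leq t\text{ for some }a\in C_t(p)\}
\]
is finite. It contains $\alpha(p)$, and it increases with $t$. Define
\[
m(p,e):=\int_0^{\ell(p)/2}\one\{e\in\partial S_t(p)\}\,dt .
\]
Applying \eqref{eq:cover} to $S_t(p)$ and integrating over $t$ gives (b).

It remains to prove (c). By the triangle inequality,
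\begin{equation}\label{eq:near}
\text{if $x\in S_t(p)$, $b\in B$, and $d_\ell(x,b)\leq t$, then $b\in C_t(p)$.}
\end{equation}
So if $S_t(p)$ and $S_t(q)$ meet, then $C_t(p)$ and $C_t(q)$ meet, and hence are equal. Comparing least elements gives $\alpha(p)=\alpha(q)$, and so $p=q$. Thus, for each fixed $t$, the sets $S_t(p)$ are pairwise disjoint.

Let $h(x):=\inf_{b\in B}d_\ell(x,b)$. Fix an edge $e=\{x,y\}$ and put
\[
u:=\frac{h(x)+h(y)+\ell(e)}2 .
\]
Since $|h(x)-h(y)|\leq\ell(e)$, we have $u\geq\max\{h(x),h(y)\}$. We claim that
\begin{equation}\label{eq:window}
\text{if $x\in S_t(p)$ and $y\notin S_t(p)$, then $h(x)\leq t\leq u$.}
\end{equation}
The lower bound is clear. Suppose that $t>u$, and choose $b_x,b_y\in B$ with
\[
d_\ell(x,b_x)<h(x)+(t-u)\leq t,\qquad d_\ell(y,b_y)<h(y)+(t-u)\leq t .
\]
Then $b_x\in C_t(p)$ by \eqref{eq:near}. Also $d_\ell(b_x,b_y)<2u+2(t-u)=2t$, so $b_y\in C_t(p)$. Therefore $y\in S_t(p)$, a contradiction. This proves \eqref{eq:window}, and the same holds with $x$ and $y$ exchanged.

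For each $t$, at most one of the sets $S_t(p)$ contains $x$, and at most one contains $y$. Hence
\[
\sum_{p\in\cM}m(p,e)\leq\int_0^\infty\big(\one_{[h(x),u]}(t)+\one_{[h(y),u]}(t)\big)\,dt=2u-h(x)-h(y)=\ell(e).\qedhere
\]
\end{proof}

The construction involves no choices other than the order on $V$. If $\ell$ is multiplied by a positive constant, then $\cM$, the paths $P_p$, and the ratios $m(p,e)/\ell(P_p)$ do not change. This is what lets us transfer it to mcp graphs.

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
We work inside $[B]$. On each component we take $\ell:=\w^{e_0}$, where $\w$ is the cocycle of $\mu$ and $e_0$ is any edge of the component. Different choices of $e_0$ give proportional length functions.

We first check that the hypothesis of Lemma~\ref{lem:moats} holds in a.e.\ component. Let $Y$ be the union of the components that meet $B$ in a nonempty finite set. There is a Borel set $F$ consisting of exactly one edge from each of them. By \eqref{eq:mtp} with $\varphi(e',e)=\one_F(e)$,
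\[
\int_F\sum_{e'\sim e}\w^e(e')\,d\mu(e)=\mu(E(\cG[Y]))<\infty .
\]
So a.e.\ component in $Y$ has finite total length, and in particular has a ray of finite length. We discard the exceptional components.

Apply the construction of Lemma~\ref{lem:moats} in every remaining component, using the Borel linear order on $X$. Let $\cH$ be the union of all the resulting paths and rays. It does not depend on the choices of $e_0$. For edges $e'\sim e$, put
\[
\varphi(e',e):=c(e)\sum_{p\in\cM:\ e'\in P_p}\frac{m(p,e)}{\ell(P_p)},
\]
which does not depend on these choices either.

Both $\cH$ and $\varphi$ are Borel. Indeed, by K\H{o}nig's lemma, a finite path extends to a ray of length at most $t$ if and only if it has extensions with arbitrarily many edges and length at most $t$. So $\delta$ is Borel, and the lexicographically first shortest ray can be built one vertex at a time in a Borel way. The rest of the construction uses only quantification over vertices and finite subsets of a component, and the length of an interval of values of $t$.

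By (a), $\cH$ contains a.e.\ point of $B$. Every component of $\cH$ meets $B$, so $\cH$ is aperiodic. If $e'$ is an edge of $\cH$, then it lies on some $P_p$, and (b) gives
\[
\sum_{e\sim e'}\varphi(e',e)\geq\frac12 .
\]
On the other hand, fix an edge $e$ and compute with $\ell=\w^e$, so that $\ell(e)=1$. By (c),
\[
\sum_{e'\sim e}\varphi(e',e)\,\w^e(e')
=c(e)\sum_{p\in\cM}\frac{m(p,e)}{\ell(P_p)}\sum_{e'\in P_p}\ell(e')
=c(e)\sum_{p\in\cM}m(p,e)\leq c(e).
\]
The Mass Transport Principle \eqref{eq:mtp} now yields $\frac12\mu(E(\cH))\leq\int c\,d\mu$.
\end{proof}

\subsection{Graphs with finitely many ends}\label{sec:ends}

\begin{proof}[Proof of Proposition~\ref{prop:ends}]
(i) Let $G$ be a component with $\kappa$ ends, where $3\leq\kappa<\infty$. Call a finite connected set $K$ in $G$ \textbf{central} if $G-K$ has $\kappa$ infinite components. Every sufficiently large ball is central.

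We claim that any two central sets $K,K'$ in $G$ intersect. Otherwise, $K'$ lies in a component $U$ of $G-K$, and $K$ lies in a component $U'$ of $G-K'$. At least $\kappa-1$ infinite components of $G-K$ differ from $U$. Each of them is a component of $G-(K\cup K')$, and is adjacent to $K$, so it lies in $U'$. Likewise, at least $\kappa-1$ infinite components of $G-K'$ differ from $U'$, and they too are components of $G-(K\cup K')$. This gives $2\kappa-2>\kappa$ infinite components, a contradiction.

So a maximal pairwise disjoint Borel family of central sets has exactly one member in each component, and $\cG$ is smooth.

(ii) Let $f$ be a Borel one-ended function on $X$. The forward orbit of each vertex is a ray. Let $F$ be the Borel set of edges $\{x,y\}$ such that, after some finite set is deleted, the forward orbits of $x$ and $y$ eventually lie in different components. It suffices to show that $F$ meets every component $G$ in a nonempty finite set.

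Choose a finite set $K$ such that $G-K$ has two infinite components $U_1$ and $U_2$. Let $W$ be the set of vertices of $G$ whose forward orbit eventually lies in $U_1$. Since $G$ has exactly two ends, the edges of $F$ in $G$ are exactly those of $\partial W$. Only finitely many vertices have a forward orbit that meets $K$, and every other vertex of $U_i$ has its whole forward orbit in $U_i$. Hence $W$ differs from $U_1$ by a finite set, and $\partial W$ is finite and nonempty.
\end{proof}

\section{Implications for group actions and percolation theory}\label{sec:applications}

Theorem~\ref{thm:main} applies to the Schreier graph of every free Borel action of a finitely generated group that is not virtually cyclic, for every generating set and every measure. For fundamental groups of manifolds, we apply it to the dual graph of a triangulation. The passage from a forest in the dual graph to a complex of lower dimension is the one used in \cite{CGMT}.

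\begin{proof}[Proof of Corollary~\ref{cor:manifold}]
Let $D$ be the graph whose vertices are the $d$-simplices of $\widetilde M$, two of them being adjacent if they share a $(d-1)$-face. It is connected and locally finite, and $\Gamma$ acts freely on its vertices with finitely many orbits. A contractible manifold without boundary of dimension at least $2$ has one end, so $\Gamma$ and $D$ are one-ended.

Let $Y:=(X\times V(D))/\Gamma$, which is a standard Borel space. Join $[x,\sigma]$ to $[x,\tau]$ whenever $\sigma$ and $\tau$ are adjacent in $D$. Since the action on $X$ is free, $\sigma\mapsto[x,\sigma]$ is an isomorphism from $D$ onto a component of this Borel graph. Fix $\sigma_0\in V(D)$, and push $\nu$ forward to $Y$ by $x\mapsto[x,\sigma_0]$. Theorem~\ref{thm:main} then gives a $\Gamma$-invariant conull Borel set of points $x$, and an equivariant Borel assignment of a one-ended function $f_x$ on $D$ to each of them.

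Let $K_x$ be the $(d-1)$-skeleton of $\widetilde M$ with the interiors of all the faces $\sigma\cap f_x(\sigma)$ removed. For a finite set $W$ of $d$-simplices that is closed under $f_x$-preimages, let $K_x(W)$ be the union of $K_x$ and the closed simplices in $W$. If $W$ is nonempty, choose $\sigma\in W$ with $f_x(\sigma)\notin W$. Then $\sigma\cap f_x(\sigma)$ is a free face of $K_x(W)$, and collapsing $\sigma$ through it gives $K_x(W\setminus\{\sigma\})$. The set $W\setminus\{\sigma\}$ is again closed under preimages. By induction, $K_x(W)$ deformation retracts onto $K_x$.

Since $f_x$ is one-ended, every compact subset of $\widetilde M$ lies in some $K_x(W)$. So the inclusion $K_x\to\widetilde M$ is a weak homotopy equivalence, and $K_x$ is contractible by Whitehead's theorem.
\end{proof}

We turn to random graphs. Give the vertices of a random rooted graph $(G,o)$ independent labels, uniform on $[0,1]$. A random subgraph is a \textbf{factor of i.i.d.} if it is obtained from the labeled graph by a Borel rule that commutes with isomorphisms and does not depend on the root. Rerooting turns the space of labeled rooted graphs into a Borel graph, a standard device \cite{Gab,AL}. This Borel graph is pmp only when $(G,o)$ is unimodular, in which case Corollary~\ref{cor:perc} follows from \cite{CGMT}. Since Theorem~\ref{thm:main} allows any measure, that restriction disappears.

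\begin{proof}[Proof of Corollary~\ref{cor:perc}]
Let $X$ be the standard Borel space of isomorphism classes $[G,o,\xi]$ of infinite, connected, locally finite rooted graphs with an injective labeling $\xi\colon V(G)\to[0,1]$. Join $[G,o,\xi]$ to $[G,o',\xi]$ whenever $o$ and $o'$ are adjacent. An injectively labeled graph has no nontrivial automorphisms, so $v\mapsto[G,v,\xi]$ is an isomorphism from $G$ onto a component of this Borel graph. Let $\nu$ be the law of the given random graph with i.i.d.\ labels. The two-ended components form a null set, so Theorem~\ref{thm:main} gives a Borel one-ended spanning forest on an invariant conull set. Pulling it back along $v\mapsto[G,v,\xi]$ gives the required rule.

Now consider a $\Gamma$-invariant percolation. Choose a vertex $o$ independently of it, from a distribution that gives every vertex positive probability. Condition on the event that the cluster of $o$ is infinite and not two-ended; if this event is null, there is nothing to prove. The first part gives a rule that a.s.\ succeeds on this cluster. By the choice of $o$, it a.s.\ succeeds on all such clusters at once. The rule commutes with isomorphisms, so the joint law of the percolation and the forests is $\Gamma$-invariant.
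\end{proof}

\end{document}
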